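\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\Stab}{\mathsf{Stab}}
\newcommand{\vf}{\mathsf{VF}}
\newcommand{\of}{\mathsf{OF}}
\newcommand{\tf}{\mathsf F}
\newcommand{\A}{\mathsf A}
\newcommand{\bA}{\bar{\mathsf A}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\cl}{cl}

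\title{Equivariant generalized McCool groups are of type $\vf$\\ for every acting group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bestvina, Feighn and Handel proved that the outer automorphisms of $F_n$ that preserve finitely many given conjugacy classes of finitely generated subgroups, and commute with a given finite subgroup of $\Out(F_n)$, form a group of type $\vf$. We show that the finite subgroup can be replaced by an arbitrary subgroup.

In particular, the centralizer of every subgroup of $\Out(F_n)$ is of type $\vf$, and we prove the same for $\Aut(F_n)$. For centralizers of cyclic subgroups this is a recent theorem of Andrew, Guerch, Horbez and Wade.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F=F_n$ be a free group of finite rank $n\ge2$. Let $\vec H$ and $\vec K$ be families of conjugacy classes of subgroups of $F$, and let $\alpha:\mathsf G\to\Out(F)$ be a homomorphism. As in \cite{bfh}, $\Out(F;\vec H^{(t)},\vec K,\alpha)$ is the group of outer automorphisms that act trivially on each member of $\vec H$, preserve each member of $\vec K$, and centralize $\alpha(\mathsf G)$. Here acting trivially on $[H]$ means having a representative that is the identity on $H$. A group has \emph{type $\tf$} if it has a finite classifying space, and \emph{type $\vf$} if a subgroup of finite index does.

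\begin{theorem}\label{T1}
Let $\mathsf G$ be any group, $\alpha:\mathsf G\to\Out(F)$ any homomorphism, $\vec H$ any family of conjugacy classes of subgroups, and $\vec K$ a finite family of conjugacy classes of finitely generated subgroups. Then $\Out(F;\vec H^{(t)},\vec K,\alpha)$ is of type $\vf$. In particular, it is finitely presented.
\end{theorem}

For finite $\mathsf G$ this is the finiteness statement in the main theorem of Bestvina, Feighn and Handel \cite{bfh}, which builds on Culler--Vogtmann \cite{cv} and Krsti\'c--Vogtmann \cite{kv}. They ask in \cite[Section~2]{bfh} for which data these groups are of type $\vf$. Theorem~\ref{T1} shows that no hypothesis on $\alpha$ is needed. Neither hypothesis on $\vec K$ can be dropped; see Remark~\ref{r:sharp}.

Our induction requires a version with base points. Identify $F$ with the group of inner automorphisms, so that $ege^{-1}=e(g)$ for $e\in\Aut(F)$ and $g\in F$. For $s\ge0$ set
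$$\Gamma_s=\Gamma_s(F)=\{(\theta;\Theta_1,\dots,\Theta_s)\in\Out(F)\times\Aut(F)^s\mid\text{each $\Theta_i$ represents $\theta$}\}.$$

\begin{theorem}[Generalized Theorem~\ref{T1}]\label{T2}
Consider a set of conditions of the following forms, where the automorphism $e\in\Aut(F)$, the nontrivial finitely generated subgroup $K\le F$ and the indices $i,j$ may vary from one condition to another:
\begin{enumerate}
\item[\rm(C1)] $\theta$ commutes with the outer class of $e$;
\item[\rm(C2)] $e\Theta_ie^{-1}=\Theta_j$;
\item[\rm(C3)] $\theta[K]=[K]$;
\item[\rm(C4)] $\Theta_i(K)=K$ and $\Theta_i\Theta_j^{-1}\in K$.
\end{enumerate}
If only finitely many conditions have the form {\rm(C3)} or {\rm(C4)}, then the group of solutions in $\Gamma_s$ is of type $\vf$.
\end{theorem}

\begin{corollary}\label{c:cent}
The centralizer of every subset of $\Out(F)$ is of type $\vf$. The same holds in $\Aut(F)$.
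\end{corollary}

For a single element, Corollary~\ref{c:cent} is due to Andrew, Guerch, Horbez and Wade \cite{aghw}; before their work even finite generation was open. Earlier cases include fully irreducible elements \cite{bfh:lam}, Dehn twists \cite{rw} and elements of linear growth \cite{am}. The proof in \cite{aghw} goes through canonical splittings of the mapping torus $F\rtimes\Z$. It also shows that $\Out(F\rtimes\Z)$ and its McCool subgroups are of type $\vf$, which we do not recover. We do not use the results of \cite{aghw}.

\begin{remark}
For finite $\mathsf G$, the paper \cite{bfh} also solves the orbit problem and computes presentations. We make no algorithmic claim. For $\mathsf G=\Z$ the orbit problem contains the conjugacy problem in $\Out(F)$.
\end{remark}

We study the dynamics of the group $\A$ of solutions, and not those of $\mathsf G$. If $\A$ virtually fixes a free splitting, we rewrite the conditions as conditions of the same four forms on the vertex groups and induct on rank (Section~\ref{s:free}). Otherwise, by Guirardel--Horbez \cite{gh}, $\A$ contains an element that is fully irreducible relative to a free factor system. If $\mathsf G$ rescales its attracting tree, then $\A$ maps onto $\Z$ with a simpler kernel. If not, we find a subgroup $V\le F$ on which the conditions amount, up to finite index, to commuting with a finite group. This is Proposition~\ref{p:extend}, the main point of the proof. It lets us build $\A$ from simpler solution groups.

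Several ingredients are adapted from earlier work. Lemma~\ref{l:canonical} is a version of a result in \cite[Section~6]{gh:me}. Section~\ref{s:trees} gives relative forms of arguments from \cite{bfh:lam}. The use of transverse coverings to study stabilizers of arational trees goes back to Guirardel and Levitt; see \cite[Section~6]{gh} and \cite[Section~5]{hw}. Transverse coverings built from minimal subtrees, and a final appeal to \cite{bfh}, also occur in \cite{aghw}.

The last section applies the theorem to automorphisms of extensions of $F$.

\section{Systems of Conditions}

A set of conditions as in Theorem~\ref{T2}, with only finitely many of the forms (C3) and (C4), is called a \emph{system}. The groups $K$ occurring in it are the \emph{subgroups of the system}. We always write $E$ for the subgroup of $\Aut(F)$ generated by $F$ and the automorphisms $e$ occurring in the system. A bar denotes the image in $\Out(F)$. Thus if $\A$ is a group of solutions, then $\bA$ and $\bar E$ commute. The coordinates of $a\in\Gamma_s$ are written $\theta(a)$ and $\Theta_i(a)$.

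\begin{proof}[Proof of Theorem~\ref{T1} and Corollary~\ref{c:cent}, assuming Theorem~\ref{T2}]
By \cite[Corollary~1.6]{gl}, acting trivially on $\vec H$ is equivalent to fixing finitely many conjugacy classes $[g_i]$. Take $s=0$, and impose (C1) for the elements of $\alpha(\mathsf G)$ and (C3) for the members of $\vec K$ and the groups $\langle g_i\rangle$. The solution group contains $\Out(F;\vec H^{(t)},\vec K,\alpha)$ with finite index. For centralizers in $\Aut(F)$, take $s=1$ and use (C2).
\end{proof}

\begin{remark}\label{r:sharp}
For $n\ge3$ the Torelli group is not of type $\vf$ \cite{bbm}. It is deduced in \cite[Section~2]{bfh} that the members of $\vec K$ cannot be allowed to be infinitely generated. A variation shows that $\vec K$ cannot be allowed to be infinite. Let $K_1,K_2,\dots$ list the normal subgroups of prime index. An outer automorphism preserves all of them if and only if it acts by a scalar on $H^1(F;\Z/p)$ for every prime $p$, that is, by $\pm1$ on $H_1(F;\Z)$. So their common stabilizer contains the Torelli group with index two.
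\end{remark}

\section{Background}

An object is \emph{periodic} under a group, or under an element, if its orbit is finite. A subgroup of $F$ is called periodic if its conjugacy class is. When no group is named, the group is $\bA$. We use the following facts.

\begin{enumerate}
\item[(B1)] Let $K,L\le F$ be nontrivial and finitely generated. Then $K\cap L$ is finitely generated, and $K\cap gLg^{-1}\ne1$ for only finitely many double cosets $KgL$. Hence if $K$ and $L$ are periodic, so is $K\cap L$. The group $K$ has finite index in its normalizer. If $\Theta\in\Aut(F)$ and $\Theta(K)\le K$, then $\Theta(K)=K$. These statements are classical.

\item[(B2)] Each fixed subgroup $\Fix(e)$ is finitely generated, and the noncyclic fixed subgroups of the representatives of one outer class fall into finitely many conjugacy classes. If $\Fix(e)=1$, then $e$ fixes only finitely many points of $\partial F$ \cite{bh,gjll}. Every set of automorphisms has the same fixed subgroup as one of its finite subsets, by the chain condition of Martino and Ventura; see \cite[Theorem~1.8]{gl}.

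\item[(B3)] The groups $Mc(\vec H)$ of outer automorphisms acting trivially on a family $\vec H$ satisfy the descending chain condition. Each is the stabilizer of a finite sequence of conjugacy classes of elements \cite[Theorem~1.5, Corollary~1.6]{gl}.

\item[(B4)] Let a free group of finite rank $r$ act minimally and nontrivially on an $\R$-tree with trivial arc stabilizers. The point stabilizers have rank less than $r$ and fall into finitely many conjugacy classes. There are finitely many orbits of directions at branch points, and the translation lengths span a finite dimensional $\mathbb Q$-vector space \cite{gab}. An equivariant map to this tree from a free splitting, linear on edges, has \emph{bounded backtracking}: the image of a segment stays uniformly close to the segment joining the images of its endpoints. (This is in \cite{gjll} for free simplicial actions, and every free splitting is a collapse of one.)

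\item[(B5)] The profinite completion $\hat F$ has trivial center, and $\Out(F)\to\Out(\hat F)$ is injective \cite{gr}. Let $K,L\le F$ be finitely generated, and write $\cl$ for closure in $\hat F$. By M.~Hall's theorem, $\cl(K)=\hat K$ and $\cl(K)\cap F=K$. Further, $\cl(K)\cap\cl(L)=\cl(K\cap L)$ \cite{wz}, and the normalizer of $\cl(K)$ is the closure of the normalizer of $K$ \cite{rz}. If $K$ and $L$ are not conjugate, then their images in some finite quotient are not conjugate \cite{cz}.

\item[(B6)] A group acting simplicially and cocompactly on a contractible complex, with simplex stabilizers of type $\tf$, has type $\tf$. Type $\tf$ is preserved by extensions \cite[Chapter~7]{geo}.
\end{enumerate}

Arcs are always nondegenerate. All actions on $\R$-trees below have trivial arc stabilizers. So a nontrivial elliptic subgroup has a unique fixed point, and this point lies in every subtree that the subgroup preserves. For $K$ nontrivial and finitely generated, $T_K$ denotes the minimal subtree of $K$ in $T$, which is the fixed point if $K$ is elliptic.

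A \emph{free splitting} $R$ is a minimal nontrivial simplicial $F$-tree with trivial edge stabilizers. Write $F_v$ for the stabilizer of a vertex $v$, and $\Stab^0(R)\le\Out(F)$ for the group that preserves $R$ and each orbit of oriented edges. The \emph{level three subgroup} of $\Out(F)$ is the kernel of the action on $H_1(F;\Z/3)$; it is torsion-free. A free splitting is determined by its one-edge collapses, and these are determined by their vertex groups. This gives one more fact.

\begin{enumerate}
\item[(B7)] The level three elements that preserve the conjugacy class of each vertex group of each one-edge collapse of $R$ form a finite index subgroup of $\Stab^0(R)$.
\end{enumerate}

\section{The Congruence Topology}

One cannot simply replace $\tf$ by $\vf$ in (B6), a difficulty pointed out in \cite[Section~3]{gl}. We therefore keep track of which finite index subgroups have type $\tf$.

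By (B5), $\Gamma_s$ embeds in the profinite group $\Out(\hat F)\times\Aut(\hat F)^s$. We give $\Gamma_s$ and its subgroups the induced topology. On $F\le\Aut(F)$ this is the profinite topology. In any subgroup of $\Gamma_s$, open subgroups have finite index, and closed subgroups of finite index are open.

\begin{lemma}\label{l:top}
\begin{enumerate}
\item The solution group of a system is closed.
\item If $V\le F$ is finitely generated and equal to its normalizer, then restriction from the stabilizer of $[V]$ in $\Out(F)$ to $\Out(V)$ is continuous.
\item If $P\ne P'$ are nontrivial vertex stabilizers of a free splitting, then an automorphism preserving both $P$ and $P'$ is a continuous function of its outer class.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conditions (C1) and (C2) are closed because the topology is Hausdorff. Conditions (C3) and (C4) are closed by (B5).

(2) The stabilizer of $\cl(V)=\hat V$ in $\Aut(\hat F)$ is compact and meets $\hat F$ in $\cl(V)$. So its continuous map to $\Out(\hat V)$ descends continuously to its image in $\Out(\hat F)$.

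(3) The groups $\cl(P)$ and $\cl(P')$ are their own normalizers and intersect trivially. So the compact group preserving both maps injectively to $\Out(\hat F)$, and hence homeomorphically onto its image.
\end{proof}

\begin{definition}
A subgroup of $\Gamma_s$ is \emph{admissible} if it is an open subgroup of the solution group of a system. A subgroup of $\Gamma_s$ has \emph{type $\of$} if it has an open subgroup of type $\tf$.
\end{definition}

We will prove Theorem~\ref{T2} in the following form.

\begin{theorem}\label{T3}
Every admissible group has type $\of$.
\end{theorem}

A group has type $\of$ if and only if any one of its open subgroups does. By Lemma~\ref{l:top}(1), an admissible subgroup of finite index is open. So we may always replace an admissible group $\A$ by its level three part, by the stabilizer of the class of a periodic finitely generated subgroup, or, using (B7), by an open subgroup mapping into $\Stab^0(R)$ for a periodic free splitting $R$. We call passing to an open subgroup \emph{shrinking} $\A$. It does not change the system.

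\begin{lemma}\label{l:comb}
A subgroup $\A\le\Gamma_s$ has type $\of$ in each of the following cases.
\begin{enumerate}
\item It acts simplicially and cocompactly on a contractible complex, with simplex stabilizers of type $\of$.
\item Some homomorphism defined on $\A$ has kernel of type $\of$ and maps an open subgroup onto a group of type $\tf$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), a small enough open normal subgroup of $\A$ meets the stabilizers of finitely many orbit representatives in groups of type $\tf$. By normality the same holds for all simplices. In case (2), a small enough open subgroup has both kernel and image of type $\tf$. Apply (B6).
\end{proof}

\begin{lemma}\label{l:inner}
Let $\A$ be admissible.
\begin{enumerate}
\item For each $i$ there is a finite nonempty family $\cL_i$ of finitely generated $\Theta_i(\A)$-invariant subgroups of $F$ such that $\Theta_i(\A)$ contains a finite index subgroup of $I_i:=\bigcap\cL_i$. Each member of $\cL_i$ is nontrivial or is $\Fix(e)$ for some $e$ centralizing $\Theta_i(\A)$.
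\item If $\bA$ is finite, then $\A$ has type $\of$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a graph on $\{1,\dots,s\}$ with one edge for each condition (C2), and let $J$ be the component of $i$. Using a maximal tree, rewrite the conditions (C2) on $J$ to say that $\Theta_j=e_j\Theta_ie_j^{-1}$ for $j\in J$ and that $\Theta_i$ centralizes a set $\mathcal S\subset E$ containing $1$. Let $\cL_i$ consist of finitely many groups $\Fix(e)$, $e\in\mathcal S$, with intersection $\Fix(\mathcal S)$, together with the groups $e_j^{-1}(K)$ for which $K$ and $j\in J$ occur in the same condition (C4). For $x\in I_i$ we get a solution by setting $\theta=1$, $\Theta_j=e_j(x)$ for $j\in J$, and $\Theta_k=1$ for $k\notin J$. This proves (1).

Choose one $i$ in each component. The solutions just described generate a copy of $\prod I_i$, which has type $\tf$. It consists of the solutions with $\theta=1$ such that $\Theta_j\in K$ whenever $j$ and $K$ occur in the same condition (C4). So it is closed, and by (B1) it has finite index in the group of solutions with $\theta=1$. This proves (2).
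\end{proof}

\section{Periodic Free Splittings}\label{s:free}

The goal of this section is the following proposition.

\begin{proposition}\label{p:free}
Assume Theorem~\ref{T3} for nonabelian free groups of rank less than $n$. If $\A$ is admissible and some free splitting is periodic, then $\A$ has type $\of$.
\end{proposition}

\subsection{Choosing the Splitting}

Each edge of a free splitting partitions $\partial F$ into two nonempty clopen sets, one for each half-tree. They are the limit sets of the sets $\{g\in F\mid gv\text{ lies in the half-tree}\}$, for any vertex $v$. They can also be read off in any refinement of the splitting to a locally finite tree with free action.

\begin{lemma}[cf.\ {\cite[Section~6]{gh:me}}]\label{l:canonical}
If some free splitting is periodic, then there is a periodic free splitting whose nontrivial vertex stabilizers are permuted by $E$.
\end{lemma}

\begin{proof}
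Let $R$ and $R'$ be periodic, and let $\Delta\le\Aut(F)$ be the preimage of $\bA\cap\Stab^0(R)\cap\Stab^0(R')$. It acts on both trees. We claim that the stabilizer in $\Delta$ of an edge of $R$ is elliptic in $R'$.

This stabilizer preserves a partition $\partial F=Z\sqcup Z^c$ into clopen sets. Call a half-tree of $R'$ \emph{pure} if its clopen set lies in $Z$ or in $Z^c$. Fix a vertex of $R'$. By compactness of $\partial F$, for all but finitely many edges the half containing this vertex is impure and the other half is pure. So the edges that do not have exactly one pure half form a finite invariant set. If it is nonempty, the claim follows. Otherwise, direct each edge towards its impure half. At most one edge leaves any vertex, and there is no infinite directed ray. So there is a unique sink, and it is fixed.

By the claim, we can $\Delta$-equivariantly replace each vertex of $R$ by a copy of $R'$, attaching each old edge at a vertex fixed by its stabilizer. The minimal $F$-subtree of the result is a periodic free splitting whose vertex groups are elliptic in both $R$ and $R'$.

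Now choose a periodic $R$ whose free factor system of vertex groups is minimal. By the above, its vertex groups are elliptic in every periodic $R'$. Since $\bar E$ commutes with $\bA$, this applies to every translate of $R$ under $\bar E$. Hence $E$ permutes the maximal elliptic subgroups of $R$.
\end{proof}

Fix such an $R$, and shrink $\A$ so that $\bA$ lies in $\Stab^0(R)$ and in the level three subgroup. For $\theta\in\Stab^0(R)$ and an edge $\epsilon$, let $\sigma_\epsilon(\theta)$ be the unique representative of $\theta$ that fixes $\epsilon$. If $\epsilon$ and $\delta$ meet at a vertex with trivial stabilizer, then $\sigma_\epsilon=\sigma_\delta$. If all vertex stabilizers are trivial, then $\bA$ is trivial and Lemma~\ref{l:inner} applies. So assume that they are not.

Every edge $\epsilon$ now lies in a segment whose endpoints have nontrivial stabilizers $P,P'$ and whose interior vertices have trivial stabilizers. Hence
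\begin{equation}\label{e:section}
\sigma_\epsilon(\theta)\text{ is the unique representative of $\theta$ preserving $P$ and $P'$.}
\end{equation}
In particular $\sigma_\epsilon$ is continuous, by Lemma~\ref{l:top}(3).

\subsection{Base Points}

\begin{lemma}\label{l:base}
For each $i$, the group $\Delta=\Theta_i(\A)$ acts cocompactly on some nonempty subtree of $R$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{l:inner}(1). If $I_i\ne1$, then its minimal subtree will do. So assume $I_i=1$.

Suppose that some $\gamma\in\Delta$ is hyperbolic. If every $L\in\cL_i$ were nontrivial, the axis of $\gamma$ would lie in every $R_L$. Two of its oriented edges would then have the same image in each finite graph $R_L/L$. The unique element of $F$ carrying one to the other would lie in $I_i$, a contradiction. So $\Delta$ is centralized by some $e$ with $\Fix(e)=1$. The half-trees along the axis of $\gamma$ show that $\gamma$ acts on $\partial F$ with north-south dynamics, with poles given by the ends of the axis. These poles are fixed by $e$. By (B2), the hyperbolic elements of $\Delta$ have only finitely many axes. Each hyperbolic element permutes these axes, so there is only one. It is the required subtree.

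Suppose now that no element of $\Delta$ is hyperbolic. If $\Delta$ fixes no point, then there is a ray $\epsilon_1\epsilon_2\cdots$ such that $\Delta$ is the increasing union of the pointwise stabilizers $\Delta_k$ of $\epsilon_k\epsilon_{k+1}\cdots$. By (B2), $\Fix(\Delta)=\Fix(\Delta_k)$ for some $k$. Choose $l>j\ge k$ and $g\in F$ with $g\epsilon_j=\epsilon_l$ as oriented edges. Then $g$ is hyperbolic. Since $F$ acts freely on edges, $g\in\Fix(\Delta_k)$. Thus $\Delta$ centralizes $g$ and acts on its axis by translations. So $\Delta$ fixes this axis, a contradiction.
\end{proof}

Let $\A$ act on this subtree through $\Theta_i$. The stabilizer of a vertex or an edge is obtained by requiring $\Theta_i$ to preserve one or two nontrivial vertex groups, by \eqref{e:section}. It is therefore admissible, for a system with the same $E$. Apply Lemma~\ref{l:comb}(1) for $i=1,\dots,s$ in turn. This reduces Proposition~\ref{p:free} to the case that each $\Theta_i(\A)$ fixes a vertex $x_i$ of $R$.

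\subsection{Local Conditions}

Let $\mathsf S\le\Gamma_s$ consist of the elements $a$ such that $\theta(a)\in\Stab^0(R)$, each $\Theta_i(a)$ fixes $x_i$, and $\theta(a)$ acts trivially on each cyclic vertex group. It contains $\A$. Form a tree $R^+$ from $R$ by attaching a new terminal edge $g\eta_i$ at $gx_i$ for every $g\in F$ and every $i$. Given $a\in\mathsf S$, a representative $\Theta$ of $\theta(a)$ acts on $R^+$ by $g\eta_i\mapsto(\Theta g\Theta_i(a)^{-1})\eta_i$. So $\sigma_\epsilon(a)$ is defined for every edge of $R^+$, it is continuous in $a$, and $\sigma_{\eta_i}=\Theta_i$. Put
$$c_a(\epsilon,\delta)=\sigma_\epsilon(a)\sigma_\delta(a)^{-1}\in F.$$
Since $\sigma_{g\epsilon}=g\sigma_\epsilon g^{-1}$, we have
\begin{equation}\label{e:cocycle}
c_a(\epsilon,\delta)c_a(\delta,\zeta)=c_a(\epsilon,\zeta)\qquad\text{and}\qquad\sigma_\epsilon(a)(g)=c_a(\epsilon,g\epsilon)\,g.
\end{equation}

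Let $v$ range over orbit representatives of vertices of $R$. Let $\epsilon_1,\dots,\epsilon_r$ represent the $F_v$-orbits of edges of $R^+$ at $v$, and set
$$a_v=\big(c_a(\epsilon_2,\epsilon_1),\dots,c_a(\epsilon_r,\epsilon_1);\ \sigma_{\epsilon_1}(a)|F_v\big)\in\mathsf S_v.$$
Here $\mathsf S_v=F_v^{r-1}\rtimes\Aut(F_v)\cong\Gamma_r(F_v)$ if $F_v$ is noncyclic, and $\mathsf S_v=F_v^{r-1}$ otherwise. The map $a\mapsto(a_v)$ is an isomorphism $\mathsf S\to\prod_v\mathsf S_v$. For $s=0$ this is the standard description of the stabilizer of a free splitting \cite{bj,lev}, and each $\eta_i$ extends both sides by $F_{x_i}$. The values of $c_a$ on pairs of edges at $v$ depend only on $a_v$.

We will replace the system by conditions on the $a_v$, starting with (C3) and (C4). To a condition (C3) associate the tree $Y=R_K$. To a condition (C4) associate the convex hull $Y$ of $K\eta_i\cup K\eta_j$. In both cases $Y/K$ is finite. Consider the following condition.

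\begin{enumerate}
\item[(L1)] $c_a(\epsilon,\delta)\in K\cap F_v$ whenever $\epsilon,\delta$ are edges of $Y$ at a vertex $v$. If $Y$ is a single vertex $v$, we require instead that the representatives of $\theta(a)$ fixing $v$ preserve the $F_v$-conjugacy class of $K$.
\end{enumerate}

If $Y$ is a vertex, (L1) is equivalent to (C3). Otherwise, each $\theta(a)$ with $a\in\A$ has a representative $\Theta$ preserving $K$ and $Y$. For $a$ in a finite index subgroup, $\Theta$ can be chosen to act trivially on $Y/K$. Then $\sigma_\epsilon(a)\in K\Theta$ for all edges $\epsilon$ of $Y$, so (L1) holds. As (L1) is a closed condition, we may shrink $\A$ so that it holds throughout $\A$. Conversely, suppose $a\in\mathsf S$ satisfies (L1). By \eqref{e:cocycle}, $c_a(\epsilon,\delta)\in K$ and $\sigma_\epsilon(a)(K)\le K$ for all edges $\epsilon,\delta$ of $Y$. With (B1), this gives the original condition (C3) or (C4).

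We turn to (C1) and (C2). For $e\in E$, call an edge $\epsilon'$ of $R^+$ an \emph{$e$-match} of an edge $\epsilon$ if $e\sigma_\epsilon(a)e^{-1}=\sigma_{\epsilon'}(a)$ for all $a\in\A$. We make four observations.
\begin{itemize}
\item Every edge of $R$ has an $e$-match. Indeed, $e\sigma_\epsilon(a)e^{-1}$ represents $\theta(a)$. With $P,P'$ as in \eqref{e:section}, it fixes every edge between the vertices fixed by $e(P)$ and $e(P')$.
\item If $e\Theta_ie^{-1}=\Theta_j$ is in the system, then $\eta_j$ is an $e$-match of $\eta_i$.
\item If $\epsilon'$ is an $e$-match of $\epsilon$, then $e(g)\epsilon'$ is an $e$-match of $g\epsilon$.
\item Suppose $F_v\ne1$ and $e(F_v)=F_w$. If an edge at $v$ has an $e$-match, then it has one at $w$. Take the first edge of the shortest path from $w$ that contains the given match.
\end{itemize}
All elements of $\A$ satisfy the next two conditions.
\begin{enumerate}
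\item[(L2)] $c_a(\epsilon,\delta)=1$ whenever $\epsilon,\delta$ are adjacent and $\sigma_\epsilon=\sigma_\delta$ on $\A$.
\item[(L3)] $e(c_a(\epsilon,\delta))=c_a(\epsilon',\delta')$ whenever $e\in E$, $e(F_v)=F_w\ne1$, the edges $\epsilon,\delta$ are at $v$, and $\epsilon',\delta'$ are $e$-matches of them at $w$.
\end{enumerate}

\begin{lemma}\label{l:local}
An element $a\in\mathsf S$ satisfying {\rm(L2)} and {\rm(L3)} satisfies all conditions {\rm(C1)} and {\rm(C2)} of the system.
\end{lemma}

\begin{proof}
Fix $e\in E$. If $\epsilon'$ and $\epsilon''$ are $e$-matches of the same edge, then $\sigma_{\epsilon'}=\sigma_{\epsilon''}$ on $\A$. All edges between them then have this same section on $\A$. By (L2), $c_a(\epsilon',\epsilon'')=1$. So the validity of
$$e(c_a(\epsilon,\delta))=c_a(\epsilon',\delta')$$
does not depend on the choice of $e$-matches $\epsilon',\delta'$ of $\epsilon,\delta$. If $\epsilon$ and $\delta$ meet at a vertex with nontrivial stabilizer, the equation holds by (L3). If they meet at a vertex with trivial stabilizer, then they have the same matches and both sides equal $1$. The edges that have an $e$-match form a subtree, so by \eqref{e:cocycle} the equation holds for any two of them. Taking $\delta=g\epsilon$ for all $g\in F$ gives $e\sigma_\epsilon(a)e^{-1}=\sigma_{\epsilon'}(a)$. This implies (C1), and for $\epsilon=\eta_i$ it gives (C2).
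\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:free}]
Let $\mathsf L\subset\mathsf S$ be defined by (L1)--(L3). It contains $\A$ and consists of solutions of the system, so $\A$ is open in $\mathsf L$. It suffices to show that $\mathsf L$ is a group of type $\of$.

Sort the orbit representatives $v$ with $F_v\ne1$ into classes according to the $E$-orbit of $F_v$. Each instance of (L1)--(L3) involves a single class, so $\mathsf L$ is a direct product with one factor for each class. For a class with cyclic vertex groups the conditions are linear, and the factor is a finitely generated free abelian group.

Consider a class $v_1,\dots,v_p$ with noncyclic vertex groups. Let $P=F_{v_1}$, and choose $e_k\in E$ with $e_k(F_{v_k})=P$. For this class, (L3) is equivalent to requiring that
\begin{equation}\label{e:match}
e\sigma_\epsilon(a)e^{-1}\text{ and }\sigma_{\epsilon'}(a)\text{ agree on }F_w
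\end{equation}
for all $e,w,\epsilon,\epsilon'$ as in (L3). For one direction take $\delta=g\epsilon$ with $g\in F_v$. For the other, use that $F_w$ has trivial center. By \eqref{e:match}, the automorphisms $e_k\sigma_\epsilon(a)e_k^{-1}|P$, for $\epsilon$ at $v_k$ and $1\le k\le p$, lie in a single outer class.

Take finitely many of these automorphisms as coordinates. Include those given by the edges used to define the $a_{v_k}$. Include also, after translation to the $v_k$, one edge for each $(K\cap F_v)$-orbit of edges of $Y$ at $v$, for each $Y$ and for one vertex $v$ in each $K$-orbit belonging to this class. Every remaining automorphism is the conjugate of a coordinate by a fixed element of $P$. The relations among redundant coordinates, the conditions (L2) and the conditions \eqref{e:match} now all have the form (C2). The conditions (L1) become finitely many conditions of the forms (C3) and (C4), or (C2) when $K\cap F_v=1$.

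The factor is thus identified with the solution group of a system in some $\Gamma_r(P)$, and the projection of $\mathsf L$ to it is continuous. Since $P$ has rank less than $n$, the factor has an open subgroup of type $\tf$. The product of these subgroups and the free abelian factors is open in $\mathsf L$ and has type $\tf$.
\end{proof}

\section{Attracting Trees}\label{s:trees}

Let $\cF$ be a proper free factor system, possibly empty. It is \emph{sporadic} if it is the system of vertex groups of a one-edge free splitting; assume that it is not. Elements and subgroups conjugate into a member of $\cF$ are \emph{peripheral}. A \emph{proper relative free factor} is a nontrivial nonperipheral vertex group of a free splitting in which $\cF$ is elliptic. An outer automorphism preserving each member of $\cF$ is \emph{fully irreducible} if it has no periodic proper relative free factor. It is \emph{atoroidal} if it has no periodic nontrivial nonperipheral conjugacy class.

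\begin{theorem}[{\cite[Theorems~1 and 2]{gh}}]\label{t:gh}
A subgroup of $\Out(F)$ that preserves each member of $\cF$ and has no periodic proper relative free factor contains a fully irreducible element. If it also has no periodic nontrivial nonperipheral conjugacy class, then it contains an atoroidal fully irreducible element.
\end{theorem}

Say that $\theta$ \emph{scales} a tree $T$ by $\mu$ if $\|\theta(g)\|_T=\mu\|g\|_T$ for all $g\in F$. The representatives of $\theta$ then act on $T$ by homotheties of ratio $\mu$, compatibly with the action of $F$.

Let $\phi$ be fully irreducible, with representative $\Phi$. We recall some standard facts. There is a train track map $f:T_0\to T_0$ with $f(gx)=\Phi(g)f(x)$, where $T_0$ is a free splitting whose nontrivial vertex groups are those of $\cF$ \cite{bh,fm}. Its transition matrix is primitive, with Perron--Frobenius eigenvalue $\lambda>1$. We metrize $T_0$ so that $f$ stretches legal paths by $\lambda$. The \emph{attracting tree} $T$ is the metric quotient of $T_0$ for the pseudometric $\lim\lambda^{-k}d(f^kx,f^ky)$. The quotient map $\pi:T_0\to T$ is isometric on legal paths and satisfies $\pi f=\Phi\pi$. The action on $T$ is minimal with trivial arc stabilizers, and $\|g\|_T=\lim\lambda^{-k}\|\Phi^k(g)\|_{T_0}$; see \cite{gjll}.

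The tree $T$ is \emph{arational}: every proper relative free factor is nonelliptic and acts simplicially on its minimal subtree \cite[Section~4]{gh}. By Reynolds \cite{rey} and Horbez \cite{hor} (see \cite[Section~3.3]{gh}), one of the following holds.
\begin{itemize}
\item $T$ is \emph{relatively free}: its nontrivial point stabilizers are the groups of $\cF$.
\item $T$ is of \emph{surface type}. Then $F$ is the fundamental group of a graph of groups whose vertex groups are the members of $\cF$ and the group $\pi_1\Sigma$ of a compact surface. Its edges attach all boundary components of $\Sigma$ except one, $b$, to members of $\cF$. Up to conjugacy, the nontrivial point stabilizers of $T$ are the members of $\cF$ and $\langle b\rangle$. The nontrivial point stabilizers of $\pi_1\Sigma$ are its boundary subgroups.
\end{itemize}

The next lemma is known in various forms \cite{bfh:lam,gup}. We include a proof of the form we need.

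\begin{lemma}\label{l:unique}
Let $T'$ be a minimal nontrivial $F$-tree with trivial arc stabilizers in which $\cF$ is elliptic. If $\phi$ scales $T'$ by $\mu>1$, then $\mu=\lambda$ and $T'$ is homothetic to $T$.
\end{lemma}

\begin{proof}
Let $p:T_0\to T'$ be equivariant and linear on edges. The distance between $pf$ and $\Phi p$ is $F$-invariant, hence bounded. So the maps $\Phi^{-k}pf^k$ converge uniformly to an equivariant map $p_\infty$ into the completion of $T'$, and $p_\infty f=\Phi p_\infty$. On legal paths, $\Phi^{-k}pf^k$ backtracks by $O(\mu^{-k})$, so $p_\infty$ does not backtrack on them. The lengths of the $p_\infty$-images of the edges therefore form a nonzero nonnegative eigenvector of the transition matrix, with eigenvalue $\mu$. Hence $\mu=\lambda$, and after rescaling $T'$ the map $p_\infty$ preserves lengths of legal edge paths.

Let $g$ be hyperbolic in $T_0$. The axis of $\Phi^k(g)$ has a fundamental domain made of boundedly many legal edge paths. As $p_\infty$ has bounded backtracking, $\|\Phi^k(g)\|_{T'}=\|\Phi^k(g)\|_{T_0}+O(1)$. Dividing by $\lambda^k$ gives $\|g\|_{T'}=\|g\|_T$.
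\end{proof}

A \emph{leaf segment} is a nontrivial edge subpath of some $f^k(\epsilon)$, where $\epsilon$ is an edge of $T_0$ and $k\ge0$. Consider the equivalence relation on edges generated by lying in a common leaf segment. Its classes are subtrees, and by primitivity $F$ permutes them transitively. Fix a class $D_0$. Let $U\le F$ be its stabilizer, and put $D=\pi(D_0)$. Every arc of $T$ is a finite union of arcs each lying in a translate of $D$. The group $U$ need not be finitely generated.

\begin{lemma}\label{l:tile}
\begin{enumerate}
\item $U$ is noncyclic and contains an element $u$ that is hyperbolic in $T$.
\item Let $K\ne1$ be finitely generated and $\phi$-periodic. If $T_K$ shares an arc with $D$, then $D\subset T_K$ and $K\cap U$ has finite index in $U$. Only finitely many conjugates of $K$ have a minimal subtree containing $D$.
\item In the group of outer automorphisms that commute with $\phi$ and scale $T$ by $1$, the elements $h$ with a representative $\rho(h)$ fixing $D$ pointwise form a finite index subgroup. The map $\rho$ is a homomorphism, and $U\le\Fix(\rho(h))$.
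\end{enumerate}
\end{lemma}

\begin{proof}
Every arc of $T$ contains the image of a subinterval of an edge. So primitivity gives:
\begin{enumerate}
\item[$(*)$] if $I\subset T$ is an arc and $\gamma$ is a leaf segment, then $\Phi^k(I)$ contains an $F$-translate of $\pi(\gamma)$ for all large $k$.
\end{enumerate}

(1) A long leaf segment in $D_0$ crosses two edges $\epsilon$ and $u\epsilon$ with the same orientation. Then $u\in U$, and $u$ is hyperbolic in $T$ because $\pi$ is isometric on the segment. Since $f$ maps $D_0$ into a class, $\Phi(U)$ is conjugate into $U$. If $U$ were cyclic, $\phi$ would therefore fix the class of a generator up to inversion. This contradicts $\lambda>1$.

(2) We may assume that $K$ is not elliptic. For an arc $I$, let $\cN(I)$ be the set of cosets $gK$ with $I\subset gT_K$. We first show that $|\cN(I)|$ is at most the number of edges of $(T_0)_K/K$.

Let $g_1K,\dots,g_rK$ be distinct elements of $\cN(I)$. After shortening $I=[\pi x,\pi y]$, we find $k_i\in g_iKg_i^{-1}$ whose axes contain $I$. The distance in $T_0$ from $f^lx$ to the axis of $\Phi^l(k_i)$ is
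$$\tfrac12\big(d(f^lx,f^l(k_ix))-\|\Phi^l(k_i)\|_{T_0}\big)=o(\lambda^l),$$
and the same holds for $y$. But $d(f^lx,f^ly)\ge\lambda^l|I|$. So these $r$ axes share an edge for large $l$. Choose such an $l$ with $\Phi^l(K)$ conjugate to $K$. We obtain $r$ distinct cosets $gK$ for which the trees $g(T_0)_K$ share an edge. As $F$ acts freely on edges, the bound follows.

Let $N\ge1$ be the maximum of $|\cN(I)|$. The function $|\cN|$ is invariant under $F$ and under a power of $\Phi$, and it does not decrease on passing to a subarc. By $(*)$, $|\cN(\pi\gamma)|=N$ for every leaf segment $\gamma$. Hence $\cN(J)=\cN(\pi\gamma)$ for every arc $J\subset\pi\gamma$. It follows that $\cN$ takes one and the same value on all arcs contained in images of edges of $D_0$. This value is a finite $U$-invariant set of cosets, and all the assertions follow.

(3) By (B4), a finite index subgroup preserves the orbit of some direction at a branch point. Each $h$ in this subgroup has a representative $e$ that fixes this direction, and hence fixes an arc $I$ pointwise. The automorphism $\Phi^ke\Phi^{-k}$ also represents $h$, and it fixes $\Phi^k(I)$. By $(*)$, the image of each leaf segment is fixed pointwise by some representative of $h$. Two representatives that fix a common arc are equal. So a unique representative $\rho(h)$ fixes $D$ pointwise. Uniqueness implies that $\rho$ is a homomorphism and that $\rho(h)$ commutes with $U$.
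\end{proof}

\begin{lemma}\label{l:orbit}
Suppose that $T'$ is the image of $T$ under an element of the centralizer of $\phi$, and is not homothetic to $T$. Then some point stabilizer of $T'$ is not elliptic in $T$. The orbit of $T$ under the centralizer of $\phi$ is finite up to homothety.
\end{lemma}

\begin{proof}
The tree $T'$ is the attracting tree of $\phi$ relative to the image $\cF'$ of $\cF$. If all its point stabilizers were elliptic in $T$, then Lemma~\ref{l:unique}, applied with $\cF'$, would make $T$ and $T'$ homothetic. This proves the first assertion. The point stabilizer in question is finitely generated and $\phi$-periodic by (B4). By Lemma~\ref{l:tile}(2), a conjugate of it contains a power of $u$. So $u$ is elliptic in $T'$.

Suppose that $T_1,T_2,\dots$ is an infinite sequence of pairwise nonhomothetic trees in the orbit. By symmetry, for each $j$ some element is hyperbolic in $T_j$ and elliptic in all the other trees. Consider the finite list of conjugacy classes of nontrivial point stabilizers of $T_1\times\dots\times T_j$. On passing from $j$ to $j+1$, each entry is either kept or, by (B4), replaced by finitely many groups of smaller rank. At least one entry is replaced. This cannot go on forever.
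\end{proof}

\section{Extending Automorphisms}\label{s:extend}

\begin{notn}\label{n:setup}
Let $\A$ be admissible, with no periodic free splitting. Choose a maximal periodic proper free factor system $\cF$, and shrink $\A$ so that it preserves each member. Then $\cF$ is not sporadic, and Theorem~\ref{t:gh} gives a fully irreducible $\phi\in\bA$. We choose $\phi$ atoroidal if no nontrivial nonperipheral conjugacy class is periodic. Let $T,D,U$ be as in Section~\ref{s:trees}.

If $\phi$ was chosen atoroidal, then $T$ is relatively free, since otherwise $\phi$ would preserve the class of $\langle b\rangle$. In the other case, a periodic nonperipheral class is elliptic in $T$. So $T$ is of surface type and $\langle b\rangle$ is periodic. In both cases all point stabilizers of $T$ are periodic, and we shrink $\A$ to preserve each of their classes. Whenever we shrink $\A$, we replace $\phi$ by a positive power lying in the new group and keep $T,D,U$.
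\end{notn}

\begin{lemma}\label{l:surface}
If $T$ is of surface type, then $\bA$ preserves $[\pi_1\Sigma]$.
\end{lemma}

\begin{proof}
Let $\Theta$ represent an element of $\bA$. It preserves the set of elements that are elliptic in $T$. So $\Theta(\pi_1\Sigma)$ acts on the Bass--Serre tree of the defining graph of groups with cyclic edge stabilizers and elliptic boundary subgroups. If it had no fixed point, its minimal subtree would be dual to a family of essential curves \cite[Theorem~III.2.6]{ms}. A nonboundary element would then fix an edge and so be elliptic in $T$, which is false. Thus $\Theta(\pi_1\Sigma)$ lies in a vertex group, which must be a conjugate of $\pi_1\Sigma$. Apply (B1).
\end{proof}

\emph{For the rest of this section, assume that no element of $\bar E$ scales $T$ by a factor other than $1$.} By Lemma~\ref{l:orbit}, the $\bar E$-orbit of $T$ consists of finitely many pairwise nonhomothetic trees $T=T_1,\dots,T_m$. The group $E$ acts isometrically on their disjoint union. Representatives of $\phi$ act on all the $T_j$ by homotheties of the same ratio $\lambda>1$.

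\subsection{Pieces}

\begin{lemma}\label{l:pieces}
There is a finitely generated, noncyclic, periodic subgroup $V\le F$, not elliptic in $T$, with the following properties. Call the $E$-translates of $T_V$ \emph{pieces}, and write $V_y$ for the stabilizer in $F$ of a piece $y$.
\begin{enumerate}
\item The pieces in $T$ are the $F$-translates of $T_V$, and the stabilizer of $T_V$ in $F$ is $V$. Distinct pieces share at most one point, and each arc is covered by finitely many pieces.
\item The stabilizer $E_0$ of $T_V$ in $E$ has finite image $Q$ in $\Out(V)$.
\item There is a number $d$ with this property. Let $K$ be a subgroup of the system or a nontrivial point stabilizer of some $T_i$. If the minimal subtree of $K$ in some $T_j$ shares an arc with a piece $y$, then $[V_y:K\cap V_y]\le d$.
\item $V_y$ is elliptic in each $T_i$ that does not contain $y$.
\item A point of $y$ has nontrivial stabilizer in $V_y$ if it lies in a second piece or has nontrivial stabilizer in $F$.
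\item If $T$ is of surface type, then the point stabilizers of $V$ in $T$ are cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar E'\le\bar E$ be the finite index subgroup on which the map $\rho$ of Lemma~\ref{l:tile}(3) is defined. By (B2), $L=\Fix(\rho(\bar E'))$ is the intersection of finitely many groups $\Fix(\rho(h_k))$. Each of these contains $U$, so is noncyclic. Each is periodic by (B2), because $\bA$ commutes with $h_k$.

Let $\cK$ be the set of all $E$-images of the groups $\Fix(\rho(h_k))$, of the subgroups of the system, of the nontrivial point stabilizers of $T$, and of $\pi_1\Sigma$ in the surface case. All members of $\cK$ are finitely generated and periodic. For $Z\subset T$, put $\cK(Z)=\{K\in\cK\mid Z\subset T_K\}$. By Lemma~\ref{l:tile}(2), $\cK(J)=\cK(D)$ for each arc $J\subset D$. Define
$$W=\bigcap\cK(D),\qquad V=N_F(W).$$

The group $\rho(\bar E')F$ has finite index in $E$, so it has finitely many orbits in $\cK$. Since $\rho(\bar E')$ fixes $D$, Lemma~\ref{l:tile}(2) shows that $\cK(D)$ is a finite union of $\rho(\bar E')$-orbits. The axis of $u$ lies in $D$, so each $\Fix(\rho(h_k))$ belongs to $\cK(D)$, and $W\le L$. Groups in the same $\rho(\bar E')$-orbit have the same intersection with $L$. Hence $W$ is the intersection of finitely many members of $\cK(D)$. It is therefore finitely generated and periodic, and it contains a finite index subgroup of $U$. By (B1) the same holds for $V$, the index $d=[V:W]$ is finite, and $T_V=T_W$.

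(1) By Lemma~\ref{l:tile}(2), $T_V$ contains $D$ and is a union of translates of $D$. If $gD\subset T_V$, then $\cK(D)\subset\cK(gD)$. So $gWg^{-1}\le W$, and $g\in V$ by (B1). Thus $T_V=VD$. If $gT_V$ and $T_V$ share an arc, then they contain a common translate of $D$, so $g\in V$. Finally, suppose $e\in E$ preserves $T$. Then $eD$ shares an arc $J$ with some $gD$, and $e\cK(D)=\cK(J)=\cK(gD)$. So $e(W)=gWg^{-1}$ and $eT_V=gT_V$.

(2) The group $\rho(\bar E')$ is the identity on $W$, and hence on $V$ by uniqueness of roots. The subgroup $\rho(\bar E')V$ has finite index in $E_0$.

(3) Since $K\in\cK$ and $\cK$ is $E$-invariant, it suffices to treat $y=T_V$ and any $K\in\cK$. If $T_K$ shares an arc with $T_V$, then it contains $vD$ for some $v\in V$. So $W\le K$.

(4) Let $i\ne1$. By Lemma~\ref{l:orbit} and (3), some point stabilizer of $T_i$ contains a finite index subgroup of $V$. So $V$ is elliptic in $T_i$. Now translate by $E$.

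(5) We may work in $T$. The stabilizer of a point lying in only one piece preserves that piece. To treat the other points, form the bipartite graph joining each piece to those of its points that lie in a second piece. This is the skeleton of a transverse covering, so it is a minimal $F$-tree \cite[Section~4]{gui}. It is $\phi$-periodic, and $\cF$ is elliptic in it. Suppose an edge had trivial stabilizer. Collapsing the other orbits would give a $\phi$-periodic one-edge free splitting with $\cF$ elliptic. As $\cF$ is not sporadic, one of its vertex groups would be a proper relative free factor, contradicting full irreducibility.

(6) Some conjugate of $\pi_1\Sigma$ lies in $\cK(D)$ and so contains $W$.
\end{proof}

Shrink $\A$ so that it preserves $[V]$. Representatives of $\phi$ then permute the pieces. By (1), $V$ is its own normalizer, so there is a restriction map $\A\to\Out(V)$. Call its image $B$.

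Let $\cC$ be the set of nontrivial point stabilizers of $V$ in $T$. Let $\tilde V\le\Aut(V)$ be the preimage of $Q$, a virtually free group. For $C\in\cC$, let $\tilde C$ be the normalizer of $C$ in $\tilde V$; thus $\tilde C\cap V=C$. Define
\begin{align*}
G&=\{\nu\in\Out(V)\mid\nu\text{ centralizes $Q$ and permutes the conjugacy classes in }\cC\},\\
M&=\{\nu\in G\mid\text{for each $C\in\cC$, some representative of $\nu$ centralizes }\tilde C\}.
\end{align*}
We have $B\le G$. Indeed, suppose $\Theta$ preserves $V$ and represents an element of $\bA$. Then $\Theta$ permutes $\cC$. For $e\in E_0$, the commutator $[\Theta,e]$ lies in $F$ and normalizes $V$, so it lies in $V$.

\begin{proposition}\label{p:extend}
$B$ contains a finite index subgroup of $M$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{An Invariant Simplicial Tree}

Let $S$ be the following bipartite graph. Its \emph{black} vertices are the pieces. Its \emph{white} vertices are the points $q\in T_1\times\dots\times T_m$ with nontrivial stabilizer $F_q$. Join $y$ to $q$ if $V_y\cap F_q\ne1$. Both $E$ and the representatives of $\phi$ act on $S$. By Lemma~\ref{l:pieces}(4), the neighbors of $y$ correspond bijectively to the points of $y$ with nontrivial stabilizer. They form finitely many $V_y$-orbits.

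\begin{lemma}\label{l:tree}
$S$ is a tree.
\end{lemma}

\begin{proof}
Let $S_j$ be the graph defined in the same way using only $T_j$, and $S^{(j)}$ the one using $T_1,\dots,T_j$. By Lemma~\ref{l:pieces}(5), $S_j$ is the skeleton of the covering of $T_j$ by pieces with some terminal edges added. So it is a tree. Assume that $S^{(j-1)}$ is a tree, and let $q$ be one of its white vertices. Let $Y_q\subset S_j$ be spanned by the pieces $y$ with $V_y\le F_q$ and the points with nontrivial stabilizer in $F_q$.

If $F_q$ is elliptic in $T_j$, then $Y_q$ is a single vertex. Suppose it is not. The group $F_q$ is an intersection of point stabilizers of $T_1,\dots,T_{j-1}$. If its minimal subtree in $T_j$ shares an arc with $y$, then by Lemma~\ref{l:pieces}(3) each of these stabilizers contains a finite index subgroup of $V_y$, and hence all of $V_y$. So the minimal subtree is the union of the pieces in $Y_q$. By Lemma~\ref{l:pieces}(5), $Y_q$ is connected.

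Replace each $q$ by $Y_q$. Attach each old edge at the white vertex fixed by its stabilizer, which is nontrivial and is elliptic in $T_j$ by Lemma~\ref{l:pieces}(4). The same item shows that each piece of $T_j$ occurs in exactly one $Y_q$. The resulting tree is $S^{(j)}$.
\end{proof}

A homothety of ratio other than $1$ has at most one fixed point. So we have:
\begin{enumerate}
\item[$(**)$] an automorphism acting on every $T_j$ by a homothety of ratio other than $1$ fixes at most one white vertex.
\end{enumerate}

Let $K$ be a subgroup of the system. If $K$ is elliptic in every $T_j$, let $S_K$ be the white vertex that it fixes. Otherwise, let $S_K$ be the union of the closed stars of the black vertices $y$ with $[V_y:K\cap V_y]<\infty$. By Lemma~\ref{l:pieces}(3), such vertices exist and these indices are at most $d$.

\begin{lemma}\label{l:SK}
$S_K$ is a subtree.
\end{lemma}

\begin{proof}
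By (B1), $S_K/K$ is finite. Since $K$ is finitely generated, it also acts cocompactly on the convex hull $Y$ of $S_K$. If $Y\ne S_K$, then $Y$ has a black vertex $y\notin S_K$, say a piece of $T_j$. Its neighbors in $Y$ give a set $Z\subset y$ with at least two points and finitely many $(K\cap V_y)$-orbits. By Lemma~\ref{l:pieces}(3), $K\cap V_y$ is elliptic in $T_j$, so $Z$ is bounded.

A representative of $\phi$ preserving $K$ acts on the finite graph $Y/K$. So some representative of a positive power of $\phi$ preserves $Y$ and fixes $y$. It is a homothety of $T_j$ of ratio greater than $1$ that preserves $Z$. This is impossible.
\end{proof}

Choose $a_0\in\A$ with $\theta(a_0)=\phi$, and put $\Phi_i=\Theta_i(a_0)$. Let $\Omega$ be the set of $E$-conjugates of $\Phi_1,\dots,\Phi_s$. All its elements represent $\phi$. The next lemma places the base points in $S$.

\begin{lemma}\label{l:place}
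There is an $E$-equivariant map $x$ from $\Omega$ to the vertex set of $S$ such that:
\begin{enumerate}
\item if $\Psi\in\Omega$ preserves a subgroup $K$ of the system, then $x(\Psi)\in S_K$;
\item if $x(\Psi)=y$ is black, then the centralizer $E_\Psi$ of $\Psi$ in $E$ has finite image in $\Aut(V_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find, for one $\Psi$ in each orbit, a vertex fixed by $E_\Psi$ with these properties. Note that if $\Psi$ preserves $K$, then it preserves $S_K$. For (2), it is enough to show that $v=1$ whenever some $e\in E_\Psi$ acts on $V_y$ as conjugation by $v\in V_y$. There are three cases.

\begin{itemize}
\item \emph{$\Psi$ fixes a white vertex.} This vertex is unique by $(**)$; call it $x(\Psi)$. If it lay outside an invariant $S_K$, its projection to $S_K$ would be a second fixed white vertex.

\item \emph{$\Psi$ is elliptic and fixes no white vertex.} Its fixed set is a single black vertex $y$, which lies in every invariant subtree. Put $x(\Psi)=y$. For $v$ as above we have $\Psi(v)=v$, so $v$ is elliptic in every $T_j$. If $v\ne1$, then $\Psi$ would fix the white vertex fixed by $v$.

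\item \emph{$\Psi$ is hyperbolic.} The group $E_\Psi$ acts on the axis by translations. Suppose $e\in E_\Psi$ translated it nontrivially. Then some $e^k\Psi^l$, with $l\ne0$ and with $e^k$ preserving every $T_j$, would fix the axis. This contradicts $(**)$. So $E_\Psi$ fixes the axis, which lies in every invariant subtree. Let $x(\Psi)=y$ be a black vertex on it. An element $v$ as above normalizes the stabilizers of two distinct edges at $y$. So it fixes two points of the piece $y$, and $v=1$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Proposition~\ref{p:extend}}

Form an $E$-tree $S^+$ by attaching a terminal edge $\eta_\Psi$ at $x(\Psi)$ for each $\Psi\in\Omega$. To be sure that there are edges, also attach one free $E$-orbit of terminal edges at the black vertices. Let $\ell_1,\dots,\ell_r$ represent the $E_0$-orbits of edges of $S^+$ at the vertex $T_V$. The image $\Lambda_k\le\tilde V$ of the stabilizer of $\ell_k$ either lies in some $\tilde C$ or is finite, by Lemma~\ref{l:place}(2).

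Let $\tilde M$ be the group of tuples $(N_1,\dots,N_r)$ of representatives of a common element of $M$ such that $N_k$ centralizes $\Lambda_k$. The image of $\tilde M$ in $M$ has finite index. This is because a finite group has only finitely many embeddings in $\tilde V$ up to conjugation by $V$, and $M$ permutes them.

Let $V_y^\circ$ be the intersection of all subgroups of index at most $d$ in $V_y$, and define $V^\circ$ likewise. Consider the tuples in $\tilde M$ such that each $N_k$ acts trivially by conjugation on the finite group $\tilde V/V^\circ$, and each $N_kN_l^{-1}$ lies in $V^\circ$. They form a subgroup of finite index. Fix such a tuple. We will construct a solution of the system that preserves $[V]$ and restricts to the outer class of $N_1$. This suffices, because $\A$ has finite index in the group of solutions preserving $[V]$.

For an edge $\epsilon=e\ell_k$ at the black vertex $y=eT_V$, where $e\in E$, set $N_\epsilon=eN_ke^{-1}\in\Aut(V_y)$. This is well defined because $N_k$ centralizes $\Lambda_k$. By our choice of tuple, if $\epsilon$ and $\delta$ are edges at $y$, then $N_\epsilon N_\delta^{-1}$ is conjugation by a unique element $c(\epsilon,\delta)\in V_y^\circ$. For edges meeting at a white vertex set $c(\epsilon,\delta)=1$. Since $S^+$ is a tree, $c$ extends uniquely to all pairs of edges so that $c(\epsilon,\delta)c(\delta,\zeta)=c(\epsilon,\zeta)$. It satisfies $c(e\epsilon,e\delta)=e(c(\epsilon,\delta))$ for $e\in E$. Guided by \eqref{e:cocycle}, define
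$$\Theta_\epsilon(g)=c(\epsilon,g\epsilon)\,g\qquad(g\in F).$$
The two identities for $c$ show that $\Theta_\epsilon$ is an endomorphism of $F$ and that
\begin{equation}\label{e:theta}
\Theta_\epsilon(g)=c(\epsilon,\delta)\Theta_\delta(g)c(\epsilon,\delta)^{-1},\qquad e\Theta_\epsilon e^{-1}=\Theta_{e\epsilon}\quad(e\in E).
\end{equation}
If $\epsilon$ is at a black vertex $y$, then $\Theta_\epsilon|V_y=N_\epsilon$.

It follows that $c(\epsilon,\delta)\in\Theta_\epsilon(F)$ for adjacent edges $\epsilon,\delta$. By \eqref{e:theta}, all the $\Theta_\epsilon$ then have the same image, and this image contains every value of $c$. So it contains every $g=c(\epsilon,g\epsilon)^{-1}\Theta_\epsilon(g)$. Since $F$ is Hopfian, the $\Theta_\epsilon$ are automorphisms. They represent a single outer class $\theta$.

Let $\Theta_i$ be the automorphism $\Theta_\epsilon$ for $\epsilon=\eta_{\Phi_i}$. We check that $(\theta;\Theta_1,\dots,\Theta_s)$ is a solution. Conditions (C1) hold by \eqref{e:theta}. If $e\Theta_ie^{-1}=\Theta_j$ is in the system, then $e\Phi_ie^{-1}=\Phi_j$. Hence $e\eta_{\Phi_i}=\eta_{\Phi_j}$, and (C2) also holds by \eqref{e:theta}.

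Let $K$ be a subgroup of the system. Every black vertex $y$ of $S_K$ has $V_y^\circ\le K$. By Lemma~\ref{l:SK}, $c(\epsilon,\delta)\in K$ whenever $\epsilon$ and $\delta$ both meet $S_K$. For such $\epsilon$ we get $\Theta_\epsilon(K)\le K$, with equality by (B1). This gives (C3). If $K,i,j$ occur in a condition (C4), then $\Phi_i$ and $\Phi_j$ preserve $K$. By Lemma~\ref{l:place}(1), both $\eta_{\Phi_i}$ and $\eta_{\Phi_j}$ meet $S_K$. So $\Theta_i(K)=K$ and $\Theta_i\Theta_j^{-1}=c(\eta_{\Phi_i},\eta_{\Phi_j})\in K$.

Finally, $\Theta_{\ell_1}|V=N_1$. This completes the proof of Proposition~\ref{p:extend}.\qed

\section{Proof of Theorem~\ref{T2}}

We need one more lemma, in the setting of Proposition~\ref{p:extend}. Suppose that $T$ is relatively free. By Kurosh's theorem, $\cC$ then defines a proper free factor system of $V$. Consider the $Q$-invariant free splittings of $V$ whose set of nontrivial vertex stabilizers is $\cC$, taken without redundant vertices and ordered by collapse. Let $X$ be the geometric realization of this poset. The group $G$ acts on $X$.

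\begin{lemma}\label{l:spine}
$X$ is contractible, and $M$ acts cocompactly on it.
\end{lemma}

\begin{proof}
That $X$ is nonempty is a case of relative Nielsen realization (cf.\ \cite{hk}), and can be seen as follows. Amalgamate $\tilde V$ with $\tilde C\times\Z^2$ along $\tilde C$, for one $C$ in each $\tilde V$-conjugacy class in $\cC$. The resulting finitely presented group retracts onto $\tilde V$. The preimage of $V$ has finite index, and it is the free product of a free group and one-ended groups $C\times\Z^2$. Take a Stallings--Dunwoody tree for the amalgam, with finite edge groups and with vertex groups having at most one end. The preimage of $V$ acts with trivial edge stabilizers, and its nontrivial vertex stabilizers are the conjugates of the groups $C\times\Z^2$. The minimal subtree of $V$ is $\tilde V$-invariant and gives a vertex of $X$.

After subdividing inverted edges, the vertices of $X$ are exactly the minimal $\tilde V$-trees with finite edge stabilizers whose elliptic subgroups are the finite subgroups and the subgroups of the $\tilde C$. So $X$ is the spine of a deformation space of $\tilde V$-trees over finite groups. It is contractible by \cite[Theorem~6.1]{gl:def}.

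The quotient graphs of groups of these trees have bounded size. Their finite vertex and edge groups have order at most $|Q|$. Their infinite vertex groups are representatives of the conjugacy classes of the $\tilde C$, each occurring once. Each $\tilde C$ has finitely many conjugacy classes of finite subgroups. So there are finitely many such graphs of groups, up to isomorphisms that are the identity on the infinite vertex groups. Hence $X$ has finitely many orbits of vertices under the group of automorphisms of $\tilde V$ that agree with an inner automorphism on each $\tilde C$.

A finite index subgroup of this group preserves $V$, acts trivially on $Q$, and agrees on each $\tilde C$ with conjugation by an element of $V$. The restrictions of its elements to $V$ represent elements of $M$. So $M$ has finitely many orbits of vertices. Since each splitting has finitely many collapses, it has finitely many orbits of simplices.
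\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}, and hence of Theorem~\ref{T2}]
We induct on the rank $n$. For an admissible group $\A$, let $Mc(\A)$ be the group of all outer automorphisms fixing every $\bA$-periodic conjugacy class of elements. By the chain condition in (B3), finitely many of these classes suffice to define $Mc(\A)$. So $Mc(\A)$ contains a finite index subgroup of $\bA$. Consequently, if $\A'\le\A$ and some class is periodic for $\A'$ but not for $\A$, then $Mc(\A')\subsetneq Mc(\A)$.

Suppose the theorem fails in rank $n$. By (B3), we may choose a counterexample $\A$ with $Mc(\A)$ minimal. Shrinking $\A$ does not change $Mc(\A)$. By Proposition~\ref{p:free} there is no periodic free splitting, so we adopt Notation~\ref{n:setup}. An element that is hyperbolic in $T$ is not $\phi$-periodic. Minimality therefore gives:
\begin{enumerate}
\item[$(\dagger)$] an admissible subgroup of $\A$ has type $\of$ if the class of some element hyperbolic in $T$ is periodic for it.
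\end{enumerate}
We reach a contradiction in each of three cases.

\medskip
\noindent\emph{Case 1: some $h\in\bar E$ scales $T$ by a factor other than $1$.}
Suppose that $\psi$ preserves each member of $\cF$ and scales $T$ by $\mu>1$. The nonzero translation lengths in a proper relative free factor have a positive minimum, by arationality. So no such factor is $\psi$-periodic, and $\psi$ is fully irreducible. By Lemma~\ref{l:unique}, $T$ is its attracting tree and $\mu$ is its Perron--Frobenius eigenvalue.

Since $h$ permutes the classes of point stabilizers of $T$, we may replace it by a power to which this applies. For $\theta\in\bA$, the image of $T$ under $\theta$ has $\cF$ elliptic and is expanded by $h$. So it is homothetic to $T$, by Lemma~\ref{l:unique}. The scaling factor thus defines a nontrivial homomorphism $\chi:\A\to\R_{>0}$.

Each value $\mu>1$ of $\chi$ is an algebraic integer whose conjugates have modulus at most $\mu$. Its degree is bounded, because multiplication by $\mu$ preserves the $\mathbb Q$-span of the translation lengths of $T$; see (B4). There are only finitely many such numbers in a bounded interval. So the image of $\chi$ is infinite cyclic.

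Apply Lemma~\ref{l:tile}(1) and (3) with $h$ in place of $\phi$. We get an element $u'$, hyperbolic in $T$, whose class is fixed by a finite index subgroup of $\ker\chi$. Conversely, the stabilizer of $[\langle u'\rangle]$ in $\A$ lies in $\ker\chi$. This stabilizer is admissible and has finite index in $\ker\chi$. By $(\dagger)$, $\ker\chi$ has type $\of$. By Lemma~\ref{l:comb}(2), so does $\A$.

\medskip
In the remaining cases all of Section~\ref{s:extend} applies.

\medskip
\noindent\emph{Case 2: Case 1 does not hold, and $T$ is of surface type.}
The kernel of $\A\to B$ consists of the elements acting trivially on $[V]$. It is closed by Lemma~\ref{l:top}(2). By (B3), it has finite index in the stabilizer in $\A$ of finitely many classes of cyclic subgroups. So it is admissible, and it has type $\of$ by $(\dagger)$.

By Lemma~\ref{l:pieces}(6), the groups $\tilde C$ are virtually cyclic, so they have finite outer automorphism groups. Hence $M$ has finite index in $G$. By Proposition~\ref{p:extend}, so does $B$. The subgroup of $G$ preserving each conjugacy class in $\cC$ is an equivariant generalized McCool group of $V$ for the finite group $Q$. It is shown in \cite{bfh}, in proving the main theorem there, that such a group acts properly and cocompactly on a contractible complex. Its level three subgroup therefore has type $\tf$, and it is open in $G$. By Lemma~\ref{l:top}(2), an open subgroup of $\A$ maps onto a finite index subgroup of it. So $\A$ has type $\of$ by Lemma~\ref{l:comb}(2).

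\medskip
\noindent\emph{Case 3: Case 1 does not hold, and $T$ is relatively free.}
By Proposition~\ref{p:extend} and Lemma~\ref{l:spine}, $\A$ acts cocompactly on the contractible complex $X$, through $B$. It remains to examine the simplex stabilizers.

Recall the tree $S_1$ from the proof of Lemma~\ref{l:tree}. Its black vertices correspond to the conjugates of $V$, its white vertices to the groups of $\cF$, and its edges to nontrivial intersections. So $\bA$ preserves it. Given a vertex $R$ of $X$, replace each black vertex of $S_1$ by a copy of $R$, attach each old edge at the vertex fixed by its stabilizer, and collapse the old edges. The result is a free splitting $R^F$ of $F$, in which $R$ is the minimal subtree of $V$. So an element of $\A$ fixes $R$ if and only if it fixes $R^F$.

The stabilizer of a simplex has finite index in the stabilizer of its finest splitting $R$, and it contains all elements of $\A$ mapping into $\Stab^0(R^F)$. By (B7), it has an admissible subgroup of finite index that fixes $R^F$. It therefore has type $\of$, by Proposition~\ref{p:free}. By Lemma~\ref{l:comb}(1), so does $\A$.
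\end{proof}

\section{Automorphisms of Extensions}

\begin{corollary}
Let $1\to F\to\Pi\to\mathsf G\to1$ be exact, where $\mathsf G$ is any group. Let $\Aut_{\mathsf G}(\Pi)$ be the group of automorphisms of $\Pi$ that preserve $F$ and induce the identity on $\mathsf G$. Then $\Aut_{\mathsf G}(\Pi)$ and $\Aut_{\mathsf G}(\Pi)/F$ are of type $\vf$. If moreover $F$ is characteristic in $\Pi$, the center of $\mathsf G$ is trivial and $\Out(\mathsf G)$ is finite, then $\Out(\Pi)$ is of type $\vf$.
\end{corollary}

\begin{proof}
Let $\alpha:\mathsf G\to\Out(F)$ be the monodromy. Since $F$ has trivial center, $\Pi$ is the fiber product of $\Aut(F)$ and $\mathsf G$ over $\Out(F)$. Restriction to $F$ therefore identifies $\Aut_{\mathsf G}(\Pi)$ with the preimage in $\Aut(F)$ of the centralizer of $\alpha(\mathsf G)$. Apply Theorem~\ref{T2} to the conditions (C1), with $s=1$ and with $s=0$. Under the additional hypotheses, $\Aut_{\mathsf G}(\Pi)/F$ is the kernel of $\Out(\Pi)\to\Out(\mathsf G)$ and so has finite index.
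\end{proof}

\end{document}
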